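\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Shin}{\operatorname{Shin}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
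\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Finiteness for half-integral weight forms modulo $\ell$]{Finitely many square classes determine all half-integral weight cusp forms modulo $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime $\ell$ and a level $N$. We prove that there is a finite set of square classes, independent of the weight, on which every half-integral weight cusp form of level $N\ell^e$ with a character attains its least $\ell$-adic valuation. We also prove that the half-integral weight Hecke eigenforms modulo $\ell$ of all weights, supported on indices prime to $N\ell$, span a finite-dimensional space. This is the analogue of the finiteness theorem of Serre, Tate and Jochnowitz in integral weight. No hypothesis is made on $\ell$, on the slope, or on the Galois representation. The proof reduces to weight $3/2$, and then uses $\ell$-adic logarithms of Heegner points to embed the Fourier coefficients in a Noetherian Hecke module.
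\end{abstract}

\maketitle

\section{Introduction}

Let $\ell$ be a prime. In half-integral weight, the Hecke operators relate the coefficients $a(tn^2)$ within one square class, but they do not connect different square classes. By Waldspurger's theorem \cite{W81}, the numbers $a(t)$ for an eigenform are essentially square roots of central values of quadratic twists. For this reason many authors \cite{OS,Br,BO,AB} have asked which square classes carry coefficients that are nonzero modulo $\ell$. The model in characteristic $0$ is the following result.

\begin{theorem}[Vign\'eras \cite{Vi}]\label{thm:Vigneras}
A nonzero modular form of weight $\lambda+\frac12\geq\frac52$ on $\Gamma_1(N)$ has nonzero coefficients in infinitely many square classes.
\end{theorem}

Modulo $\ell$ there are exceptions in large weight, obtained by applying $\Theta=q\frac{d}{dq}$ to theta series. Ahlgren, Choi and Rouse \cite{ACR} classified them in the plus space of level $4$ for a range of weights, and Dicks treated forms on $\SL_2(\Z)$ with a power of the multiplier $\nu_\eta$ of Dedekind's function $\eta$. Throughout, $v$ is a prime of $\overline\Q\subset\C$ above $\ell$, with absolute value $|\cdot|_v$ and valuation ring $\cO_v$.

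\begin{theorem}[Dicks \cite{Di}]\label{thm:Dicks}
Let $\ell\geq5$, $(r,6)=1$ and $\lambda+\frac12<\frac{\ell^2}{2}$. If $f\in S_{\lambda+\frac12}(1,\nu_\eta^r)$ has coefficients in $\cO_v$ and is supported on finitely many square classes modulo $v$, then $f\equiv a\,\Theta^j(\eta)+b\,\eta^\ell\pmod v$ for some $j\geq 0$ and $a,b\in\cO_v$.
\end{theorem}

The forms $\Theta^j(\eta)$ are the simplest Hecke eigenforms modulo $\ell$, and they make up a finite list. In integral weight, such finiteness holds for all eigenforms. An eigenform supported on indices prime to $N\ell$ is determined by $a(1)$ and its eigenvalues, and by a theorem of Serre, Tate and Jochnowitz \cite{Jo82} only finitely many systems of eigenvalues modulo $\ell$ occur in level $N$.

In half-integral weight there are again finitely many systems of eigenvalues, but the eigenvalues leave one coefficient undetermined in every square class. Sturm's bound limits the number of square classes that are needed only by a multiple of the weight. Multiplicity one in characteristic $0$ does not help, because infinitely many different systems of eigenvalues have the same reduction. Whether the corresponding forms of half-integral weight are congruent is a question of Hida, which has been studied in examples and under additional hypotheses \cite{Ma,Du}.

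We prove that a fixed finite set of square classes controls all weights at once. For $4\mid N$, let $S_{\lambda+\frac12}(N,\chi)$ be the space of cusp forms defined by Shimura \cite{Sh}.

\begin{theorem}\label{thm:main}
Let $\ell$ be any prime and let $4\mid N$. There is a finite set $\Sigma$ of square-free positive integers, depending only on $\ell$ and $N$, with the following property. For all $\lambda,e\geq0$, all characters $\chi$ modulo $N\ell^e$, and all $f=\sum a(n)q^n\in S_{\lambda+\frac12}(N\ell^e,\chi)$ with algebraic coefficients,
\[
\max_{n\geq1}|a(n)|_v=\max_{t\in\Sigma,\ n\geq1}|a(tn^2)|_v .
\]
\end{theorem}

In particular, a form which vanishes modulo $\ell^m$ on these square classes vanishes modulo $\ell^m$. Our second theorem is the half-integral weight analogue of the theorem of Serre, Tate and Jochnowitz.

\begin{theorem}\label{thm:eigen}
Let $\ell$ be any prime and let $4\mid N$. Consider all $f\in S_{\lambda+\frac12}(N\ell^e,\chi)\cap\cO_v[[q]]$, for all $\lambda$, $e$ and $\chi$, such that modulo $v$
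\begin{enumerate}
\item $f$ is an eigenform of $T(p^2)$ for every prime $p\nmid N\ell$, and
\item $f$ is supported on indices prime to $N\ell$.
\end{enumerate}
The reductions of these forms span a finite-dimensional subspace of $\overline{\mathbb F}_\ell[[q]]$.
\end{theorem}

In the setting of Theorem~\ref{thm:Dicks}, this shows that every eigenform modulo $\ell$ comes from bounded weight, whatever its support.

\begin{corollary}\label{cor:eta}
For each prime $\ell\geq5$ there is a constant $\lambda_0$ with the following property. Let $(r,6)=1$, let $f\in S_{\lambda+\frac12}(1,\nu_\eta^r)$ have coefficients in $\cO_v$, and assume that $f(24z)$ is an eigenform modulo $v$ of $T(p^2)$ for all $p\nmid6\ell$. Then $\Theta^{\ell-1}(f)\equiv g\pmod v$ for some $g\in S_{\lambda'+\frac12}(1,\nu_\eta^r)$ with $\lambda'\leq\lambda_0$.
\end{corollary}

There is also a consequence for central values. If $F$ is an eigenform of weight $2k$ on $\SL_2(\Z)$ and $D$ is a fundamental discriminant with $(-1)^kD>0$, put $\mathcal L(F,D)=|D|^{k-\frac12}L(F\otimes\chi_D,k)$.

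\begin{corollary}\label{cor:L}
For each prime $\ell$ there is a constant $C$ with the following property. For every cuspidal eigenform $F$ of level $1$ and any weight, there is $D_0$ with $|D_0|\leq C$ such that $\mathcal L(F,D_0)\neq0$ and $\mathcal L(F,D)/\mathcal L(F,D_0)\in\cO_v$ for all $D$.
\end{corollary}

\begin{remark}
The square classes in Theorem~\ref{thm:main} cannot be replaced by finitely many indices, as the forms $\eta(24z)^{24j+1}$ show. Condition (2) cannot be dropped from Theorem~\ref{thm:eigen}, as the forms $\eta(24z)^{\ell^{2j}}$ show for $\ell\geq5$.
\end{remark}

\begin{remark}
The proof is not effective: it gives no bound for $\Sigma$, $\lambda_0$ or $C$. It proves finite multiplicity modulo $\ell$, and we do not claim multiplicity one.
\end{remark}

Both theorems follow from Theorem~\ref{thm:fg}, which says that the Fourier coefficients generate a finitely generated module over the $\ell$-adic Hecke algebra. The $\ell$-adic families of half-integral weight forms in \cite{Hi,St,Pa,Ra}, and the families of Heegner points in \cite{LN}, have finite slope at $\ell$. We need families over the whole Hecke algebra, and we obtain them in two steps.

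First, we use Shintani's cycle integrals to show that every form is congruent to a form of weight $3/2$. This adapts the reduction to weight $2$ through modular symbols, as in \cite{AS,St}. Second, by the Gross--Kohnen--Zagier theorem, the coefficients in weight $3/2$ are proportional to $\ell$-adic logarithms of Heegner points. These logarithms are values of $\Theta^{-1}(F)$ at ordinary points, so they are given by elements of the Hecke algebra. The formula for the logarithm is due to Bertolini, Darmon and Prasanna \cite{BDP}; see also \cite{LZZ}. Kriz and Li \cite{KL} used it to prove congruences between Heegner points. A link between $\ell$-adic forms of half-integral weight and central derivatives was conjectured by Jochnowitz \cite{Jo94}.

Section 2 states the results that we use from the literature. Section 3 treats $\ell$-adic logarithms. Section 4 reduces the problem to weight $3/2$, and Section 5 contains the proofs of the theorems and corollaries.

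\section{Background}

Fix a field isomorphism $\C\cong\C_\ell$ which induces $v$ on $\overline\Q$. Let $|\cdot|$ be the $\ell$-adic absolute value and $\cO$ its valuation ring. For a series $f=\sum a_f(n)q^n$ put $\|f\|=\sup_n|a_f(n)|$. This is finite for modular forms \cite[Lemma 8]{SS}. Galois conjugation permutes the spaces in Theorem~\ref{thm:main}, so the choice of $v$ does not matter. Replacing $N$ by $2\ell N$, we assume from now on that
\[
8\ell\mid N.
\]
Let $S$ be the set of primes dividing $N$. For $c\in\Q^\times$, let $\chi_c$ be the character of $\Q(\sqrt c)$.

\subsection*{Hecke operators}
Put
\[
\cS_\lambda=\bigcup_{e\geq0}S_{\lambda+\frac12}(\Gamma_1(N\ell^e)),\qquad \cS=\bigoplus_{\lambda\geq0}\cS_\lambda\subset\C[[q]].
\]
For a positive integer $d$ prime to $N$, let $[d]$ be the operator on $\cS$ which multiplies $S_{\lambda+\frac12}(N\ell^e,\chi)$ by $\chi(d)\chi_{-1}(d)^\lambda d^\lambda$. For $p\notin S$ and $f\in\cS$ we have
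\begin{equation}\label{eq:Hecke}
a_{T(p^2)f}(n)=a_f(p^2n)+\Big(\frac np\Big)p^{-1}a_{[p]f}(n)+p^{-1}a_{[p^2]f}(n/p^2).
\end{equation}
Let $\cH$ be the $\cO$-algebra generated by the operators $T(p^2)$ and $[d]$.

\begin{lemma}\label{lem:norm}
For $h\in\cH$ and $f\in\cS$ we have $\|hf\|\leq\|f\|$.
\end{lemma}

\begin{proof}
On sums of integral weight forms of levels $N\ell^e$, consider the operator which multiplies a form of weight $k$ and character $\epsilon$ by $\epsilon(d)d^k$. It is a diamond operator on Katz's ring of $\ell$-adic modular functions, so it preserves $\|\cdot\|$ \cite[Ch.~V]{Ka}. Let $\theta=\sum_{n\in\Z}q^{n^2}$. The operator sends $\theta f$ to $\chi_{-1}(d)d\cdot\theta\cdot[d]f$. Since $\theta$ is a unit of $\Z[[q]]$, we get $\|[d]f\|=\|f\|$. Now use \eqref{eq:Hecke}.
\end{proof}

Let $\widehat\cS$ be the completion of $\cS$, and let $\widehat\cH$ be the closure of $\cH$ under pointwise convergence on $\widehat\cS$.

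We also need a Hecke algebra in weight $2$. Let $\T_e$ be the ring generated by the operators $T_p$ with $p\notin S$ on $S_2(\Gamma_0(N^2\ell^e))$. Let $\cX$ be the set of newforms $F=\sum A_F(m)q^m$ of weight $2$ and trivial character whose level divides $N^2\ell^e$ for some $e$. The ring $\varprojlim\T_e\otimes\Z_\ell$ is a quotient of the $\ell$-adic Hecke algebra of fixed tame level. It is therefore a finite product of complete Noetherian local rings with finite residue fields \cite[Thm.~2.7]{Em}. In particular, the systems $(A_F(p))_{p\notin S}$ with $F\in\cX$ have finitely many reductions.

Let $R\subset\cO$ be the ring of integers of the completion of $\Q_\ell^{\mathrm{nr}}(\mu_8)$. It is a complete discrete valuation ring, so the completed tensor product
\[
\T:=\varprojlim\T_e\otimes R
\]
is \emph{Noetherian}. We regard its elements as functions on $\cX$, with $T_p(F)=A_F(p)$.

\subsection*{The Shimura correspondence}
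Let $G=\PGL_2$, and let $\Gt$ be the metaplectic double cover of $\SL_2(\A_f)$. A superscript $\ell$ means that the component at $\ell$ is omitted. The group $\Gt$ acts on the holomorphic forms of weight $\lambda+\frac12$ on all congruence subgroups, and the nontrivial element of the kernel of the covering acts by $-1$. The matrix $\bn(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ multiplies $a_f(n)$ by $\psi(nb)$ for $n\in\Q$, where $\psi$ is a fixed character of $\A_f$ with kernel $\widehat\Z$. A \emph{$c$-functional} is a linear form on which $\bn(b)$ acts by $\psi(cb)$.

The closure of $\Gamma_1(N)$ has a standard lift to $\Gt$, given by the multiplier of $\theta$. Let $\cK$ be its prime-to-$\ell$ part. Then $\cS_\lambda$ is the space of $\cK$-fixed cusp forms of weight $\lambda+\frac12$ with integral exponents. Put $\cU=\prod_{p\in S}(1+N\Z_p)$. For $u\in\cU$, the element $\bm(u)=\diag(u,u^{-1})$ acts on each space $S_{\lambda+\frac12}(\Gamma_1(N\ell^e))$ as a diamond operator $d^{-\lambda}[d]$ with $d\equiv1\pmod N$.

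Let $V$ be the space of $2\times2$ matrices of trace zero, on which $G$ acts by conjugation. For $c\in\Q^\times$ put $Q_c(x)=-c\det x$. Let $\omega_c$ be the Weil representation of $\Gt\times G(\A_f)$ on $C_c^\infty(V(\A_f))$ attached to $Q_c$. For $u\in\cU$ it satisfies
\begin{equation}\label{eq:Weil}
\omega_c(\bn(b))\varphi(x)=\psi(bQ_c(x))\varphi(x),\qquad \omega_c(\bm(u))\varphi(x)=\varphi(ux).
\end{equation}
Put $\check\varphi(x)=\varphi(-x)$. If $c<0$, then $Q_c$ has signature $(1,2)$. In this case the action of $-1\in\SL_2(\Z)$ shows that every $\Gt$-map $\Phi$ from $\omega_c$ to forms of weight $\frac32$ satisfies
\begin{equation}\label{eq:even}
\Phi(\check\varphi)=\Phi(\varphi).
\end{equation}

For $\lambda\geq1$, let $\cA_\lambda$ be the space of cusp forms of weight $\lambda+\frac12$ on all congruence subgroups which are orthogonal to the unary theta series. For $\lambda\geq2$ the last condition is empty. The next theorem collects results of Waldspurger \cite{W80,W81,W91}. See \cite[\S3]{BM} for a summary, and \cite{GT} for the general form of the duality in (3).

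\begin{theorem}\label{thm:Wald}
The space $\cA_\lambda$ is a direct sum of irreducible representations $\sigma=\otimes\sigma_p$ of $\Gt$, each of which occurs only once among the cusp forms of weight $\lambda+\frac12$. To each $\sigma$ is attached a newform $F_\sigma$ of weight $2\lambda$ and trivial character, generating a representation $\pi_\sigma$ of $G(\A_f)$, with the following properties.
\begin{enumerate}
\item The space of $c$-functionals on $\sigma_p$ has dimension at most one.
\item Let $\sigma\cap\cS_\lambda\neq0$ and $p\notin S$. Then $\sigma_p$ has a unique $\SL_2(\Z_p)$-fixed line and a nonzero $c$-functional for every $c$. On $\sigma\cap\cS_\lambda$ we have $T(p^2)=A_{F_\sigma}(p)\,p^{-\lambda}[p]$.
\item If $\sigma_p$ has a nonzero $c$-functional, then the space of $G(\Q_p)$-coinvariants of $\omega_{c,p}\otimes(\pi_\sigma\otimes\chi_c)_p$ has finite length, and its maximal semisimple quotient is $\sigma_p$.
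\item If $a_f(n)\neq0$ for some $f\in\sigma$, then $L(F_\sigma\otimes\chi_n,\lambda)\neq0$.
\end{enumerate}
\end{theorem}

If $\sigma\cap\cS_1\neq0$, then $F_\sigma$ is the twist of a Shimura lift of level $N\ell^e$ by a character modulo $N\ell^e$, for some $e$. Hence $F_\sigma\in\cX$.

\subsection*{Cycle integrals}
Let $c>0$, let $\Gamma\subset\SL_2(\Z)$ be a torsion-free congruence subgroup, and let $\varphi\in C_c^\infty(V(\A_f))$ be $\Gamma$-invariant. Let $\Delta$ be the group of divisors of degree zero on $\mathbb P^1(\Q)$. It is finitely generated over $\Z[\Gamma]$. Its $\Gamma$-coinvariants form the homology group $H_1$ of the modular curve relative to the cusps, which is free abelian \cite[\S4]{AS}.

A vector $x=\left(\begin{smallmatrix}x_1&x_2\\x_3&-x_1\end{smallmatrix}\right)\in V(\Q)$ with $Q_c(x)>0$ gives a polynomial $x(z)=x_3z^2-2x_1z-x_2$ and an oriented geodesic joining its roots. If $Q_c(x)/c$ is a square, let $\partial_x\in\Delta$ be the boundary of this geodesic. Otherwise let $\partial_x=(\gamma_xr)-(r)$, where $\gamma_x$ is the positive generator of the stabilizer of $x$ in $\Gamma$ and $r$ is any cusp. For $F\in S_{2\lambda}(\Gamma)$ and for a $\Gamma$-invariant homomorphism $\beta\colon\Delta\to\C$, put
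\begin{align*}
\Shin_\Gamma(\varphi,F)&=\sum_x\varphi(x)\Big(\int_{\partial_x}F(z)x(z)^{\lambda-1}\,dz\Big)q^{Q_c(x)},\\
\Shin_\Gamma(\varphi,\beta)&=\sum_x\varphi(x)\beta(\partial_x)q^{Q_c(x)}.
\end{align*}
Here $x$ runs over the $\Gamma$-orbits with $Q_c(x)>0$. The terms do not depend on the choice of $r$.

\begin{theorem}\label{thm:Shintani}
Both series are holomorphic modular forms, of weights $\lambda+\frac12$ and $\frac32$ respectively, and they are $\Gt$-equivariant in $\varphi$. Moreover:
\begin{enumerate}
\item If $\sigma\subset\cA_\lambda$ and $a_f(c)\neq0$ for some $f\in\sigma$, then every element of $\sigma$ is a linear combination of series $\Shin_\Gamma(\varphi,F)$.
\item If $\beta$ is given by integrating a cusp form of weight $2$ or its complex conjugate, then $\Shin_\Gamma(\varphi,\beta)\in\cA_1$.
\end{enumerate}
\end{theorem}

The first series is Shintani's theta lift \cite{Shin}. The second is the Kudla--Millson lift of a compactly supported class \cite{KM}; see also \cite{FM}. Parts (1) and (2) are Waldspurger's description of the image of the theta lift \cite{W80,W91}; see \cite[\S3]{BM}.

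\subsection*{Heegner points}
For a compact open subgroup $W\subset G(\A_f)$, put
\[
Y_W=G(\Q)\backslash(\C\smallsetminus\mathbb R)\times G(\A_f)/W.
\]
A cusp form $F$ of weight $2$ on $Y_W$ is a holomorphic differential on the compactification, which we view as a curve over $\C_\ell$. For $y\in Y_W$, let $L_F(y)$ be the $\ell$-adic abelian integral of $F$ from a cusp to $y$, defined by the logarithm of the Jacobian of the component containing $y$. By the Manin--Drinfeld theorem it does not depend on the cusp. It is linear in $F$, compatible with change of level and with Hecke correspondences, and zero on principal divisors of $Y_W$. In particular, $L_{gF}([z,g'])=L_F([z,g'g])$.

Let $c<0$. A vector $x\in V(\Q)$ with $Q_c(x)=n>0$ has two fixed points $z,\bar z\in\C\smallsetminus\mathbb R$, and its stabilizer $G_x$ is the torus $\Q(\sqrt{nc})^\times/\Q^\times$. For a Haar measure on $G(\A_f)$, put
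\[
J_{x,z}(\varphi,F)=\int_{G_x(\Q)\backslash G(\A_f)}\varphi(g^{-1}xg)\,L_F([z,g])\,dg .
\]
This is a finite sum, and it is a $G(\A_f)$-invariant bilinear form in $(\varphi,F)$. There is an element of $G(\Q)$ which sends $(x,z)$ to $(-x,\bar z)$, so
\begin{equation}\label{eq:conj}
J_{x,\bar z}(\varphi,F)=J_{x,z}(\check\varphi,F).
\end{equation}
Choosing one $x$ for each rational $n>0$, define
\[
Z(\varphi,F)=\sum_{n>0}\big(J_{x,z}(\varphi,F)+J_{x,\bar z}(\varphi,F)\big)q^n .
\]
For small $W$, this is $\operatorname{vol}(W)$ times the image under $L_F$ of the generating series of Heegner divisors on $Y_W$. The following is therefore a case of the Gross--Kohnen--Zagier theorem \cite{GKZ}, in the form proved by Borcherds \cite{Bo}; see \cite{YZZ} for the adelic statement.

\begin{theorem}\label{thm:GKZ}
The series $Z(\varphi,F)$ is a cusp form of weight $\frac32$, and it is $\Gt$-equivariant in $\varphi$.
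\end{theorem}

The last result that we quote combines the theorem of Bump, Friedberg and Hoffstein \cite{BFH} with the Gross--Zagier formula \cite{GZ}.

\begin{theorem}\label{thm:GZ}
Let $F$ be a newform of weight $2$ on $\Gamma_0(L)$ with $L(F,1)\neq0$. There is an imaginary quadratic field $K$, in which all primes dividing $LN$ split, such that the Heegner point $y_K$ on the abelian variety attached to $F$ has infinite order.
\end{theorem}

\section{Preliminary Results}

For $\ell\nmid M$, let $X_0(M)^{\mathrm{ord}}$ be the ordinary locus of $X_0(M)$ over $\C_\ell$, including the discs around the cusps. For every $e\geq1$ we regard it as a subset of $X_0(M\ell^e)$ by means of the canonical subgroup of order $\ell^e$. The first lemma is known in various forms \cite{BDP,KL,LZZ}. We include a proof because we need it for all $e$.

\begin{lemma}\label{lem:primitive}
Let $F\in S_2(\Gamma_0(M\ell^e))$ satisfy $a_F(m)=0$ whenever $\ell\mid m$. Then
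\[
F^*=\sum_{m\geq1}a_F(m)m^{-1}q^m
\]
is the $q$-expansion of an analytic function on $X_0(M)^{\mathrm{ord}}$, and $L_F(y)=F^*(y)$ at every point $y$ of $X_0(M)^{\mathrm{ord}}$ with good reduction.
\end{lemma}

\begin{proof}
The series $F^*$ is the limit of the $\ell$-adic modular forms $\Theta^{(\ell-1)\ell^j-1}(F)$, whose weights tend to $0$. So it is an analytic function on the ordinary locus, and $dF^*=F\,dq/q$. An abelian integral is analytic on every open disc \cite[\S3]{KRZ}. Hence $L_F-F^*$ is constant on each residue disc.

Let $y'$ be the quotient of $y$ by its canonical subgroup of order $\ell$. Let $y_1,\dots,y_\ell$ be the quotients of $y'$ by its non-canonical subgroups of order $\ell$. These points include $y$, and they all have the same reduction in $X_0(M)$. They make up the image of $y'$ under the correspondence $U_\ell$ on $X_0(M\ell^e)$. Since $U_\ell$ kills both $F$ and $F^*$, we have $\sum_iL_F(y_i)=0=\sum_iF^*(y_i)$. Therefore $\ell\,(L_F(y)-F^*(y))=0$.
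\end{proof}

Let $c$ be an integer prime to $N$, and let $M_c$ be the prime-to-$\ell$ part of $(4cN)^2$. For $F\in\cX$ put
\begin{equation}\label{eq:Fc}
F_c=\sum_{(m,cN)=1}\chi_c(m)A_F(m)q^m.
\end{equation}
This is a cusp form on $\Gamma_0(M_c\ell^e)$ for some $e$ depending on $F$. It is a pure tensor in the twist by $\chi_c$ of the representation generated by $F$. Its component at $\ell$ is the indicator function of $\Z_\ell^\times$ in the Kirillov model.

\begin{lemma}\label{lem:Tvalued}
Let $y$ be a point of $X_0(M_c)$ over $R$ with good ordinary reduction. Then the function $F\mapsto L_{F_c}(y)$ on $\cX$ belongs to $\T$.
\end{lemma}

\begin{proof}
Fix $e$. The algebra $\T_e\otimes\C$ is the algebra of all functions on the newforms of level dividing $N^2\ell^e$. So our function defines an element $t\in\T_e\otimes\C$, and we must show that $t\in\T_e\otimes R$. It suffices to show that $\mu(t)\in R$ for every $\Z$-linear map $\mu\colon\T_e\to\Z$.

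Write $\mu(T)=\sum_F\mu_FT(F)$. By Lemma~\ref{lem:primitive}, $\mu(t)$ is the value at $y$ of
\[
\sum_F\mu_FF_c^*=\sum_{(m,cN)=1}\chi_c(m)\mu(T_m)m^{-1}q^m\in\Z_\ell[[q]].
\]
By the $q$-expansion principle, this $\ell$-adic modular function is defined over $\Z_\ell$. Its value at $y$ therefore lies in $R$.
\end{proof}

The next lemma is a case of results of Burungale, Skinner and Wan \cite{BSW}.

\begin{lemma}\label{lem:log}
Let $F$ be a newform of weight $2$ with trivial character, let $A$ be its abelian variety, and let $y\in A(\overline\Q)$ have infinite order. Then the $\ell$-adic logarithm of $y$ with respect to the differential $F$ is nonzero.
\end{lemma}

\begin{proof}
The Hecke field $E$ of $F$ is totally real of degree $\dim A$. Let $\mathfrak h\subset\operatorname{Lie}A_{\overline\Q}$ be the kernel of the differential $F$. It is stable under $E$. We have $\log y\neq0$; assume that $\log y\in\mathfrak h\otimes\C_\ell$. The $\ell$-adic analytic subgroup theorem \cite[Thm.~2.2]{FP} then gives a nonzero abelian subvariety of $A_{\overline\Q}$ whose Lie algebra lies in $\mathfrak h$. The sum $B$ of its images under $E$ has the same property, so $0<\dim B<[E:\Q]$. But the degree of a totally real field of endomorphisms of $B$ divides $\dim B$. This is a contradiction.
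\end{proof}

\section{Preliminary Reduction}

Put $\cS^0=\cS_1\cap\cA_1$. We first show that every form in $\cS$ is congruent, modulo any power of $\ell$, to one of these forms of weight $\frac32$.

\begin{proposition}\label{prop:dense}
The space $\cS^0$ is dense in $\widehat\cS$.
\end{proposition}

\begin{proof}
We must approximate a given $f\in\cS_\lambda$. The Eisenstein series $E_{4(\ell-1)}$ is congruent to $1$ modulo $\ell$. After multiplying $f$ by $E_{4(\ell-1)}^{\ell^j}$ with $j$ large, we may assume that $\lambda\geq2$. We may also assume that $f$ is a nonzero element of a single $\sigma\subset\cA_\lambda$. It is enough to approximate $f$ by $\cK$-fixed elements of $\cA_1$, because averaging over $\bn(\Z_\ell)$ removes the non-integral exponents.

By Theorem~\ref{thm:Vigneras}, there are an integer $c>0$ and a prime $p\notin S$ such that $a_f(c)\neq0$ and $\operatorname{ord}_p(c)$ is odd. By Theorem~\ref{thm:Shintani}, $f$ is a linear combination of series
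\[
f'=\Shin_\Gamma(\varphi_\ell\otimes\varphi^\ell,F),
\]
where $\Gamma$ fixes both $\varphi_\ell$ and $\varphi^\ell$. After averaging over $\cK$, we may assume that each $\varphi^\ell$ is $\cK$-fixed. It suffices to approximate one such $f'$. We scale $\varphi^\ell$ to have values in $\cO$.

Choose a lattice $\Lambda=\ell^{-a}V(\Z_\ell)$ containing the support of $\varphi_\ell$. For $D\in\Delta$, the integral $\int_DF(z)x(z)^{\lambda-1}dz$ is a polynomial in $x$ with coefficients in $\C\cong\C_\ell$. So
\[
\Psi_D(x)=\varphi_\ell(x)\int_DF(z)x(z)^{\lambda-1}\,dz
\]
is a continuous function on $\Lambda$. It satisfies $\Psi_{\gamma D}(\gamma x\gamma^{-1})=\Psi_D(x)$ for $\gamma\in\Gamma$. Since $\Delta$ is finitely generated over $\Z[\Gamma]$ and $\Gamma$ acts on $\Lambda$ by isometries, the functions $\Psi_D$ are uniformly bounded and equicontinuous. We scale $F$ so that they have values in $\cO$.

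Given $m$, choose $b$ such that every $\Psi_D$ is constant modulo $\ell^m$ on each coset $\xi\in\Lambda/\ell^b\Lambda$. The stabilizer $\Gamma_\xi$ of $\xi$ in $\Gamma$ is a congruence subgroup, and $D\mapsto\Psi_D(\xi)$ is a $\Gamma_\xi$-invariant homomorphism $\Delta\to\cO/\ell^m$. The coinvariants of $\Delta$ are free, so it lifts to a $\Gamma_\xi$-invariant homomorphism $\beta_\xi\colon\Delta\to\cO$. For $x\in\xi$, the stabilizer of $x$ in $\Gamma$ lies in $\Gamma_\xi$, so $\partial_x$ is the same for the two groups. Summing over representatives $\xi$ of the $\Gamma$-orbits, we get
\begin{equation}\label{eq:approx}
f'\equiv\sum_\xi\Shin_{\Gamma_\xi}(\mathbf 1_\xi\otimes\varphi^\ell,\beta_\xi)\pmod{\ell^m}.
\end{equation}
By Theorem~\ref{thm:Shintani}, each term on the right is a $\cK$-fixed form of weight $\frac32$.

It remains to show that these terms lie in $\cA_1$. By the Eichler--Shimura isomorphism, $\beta_\xi=\beta'+\beta''$. Here $\beta'$ is given by integrating holomorphic and antiholomorphic cusp forms, and $\beta''$ is given by a $\Gamma_\xi$-invariant function on the cusps. The series attached to $\beta'$ lies in $\cA_1$.

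Let $g$ be the series attached to $\beta''$. Since $\beta''$ vanishes on $(\gamma_xr)-(r)$, all exponents of $g$ lie in $c\,\Q^{\times2}$ and so have odd valuation at $p$. They are $p$-integral because $g$ is fixed by $\SL_2(\Z_p)$. Hence $g$ is also fixed by $\bn(p^{-1}\Z_p)$. These two groups generate the whole metaplectic cover of $\SL_2(\Q_p)$, since they generate $\SL_2(\Q_p)$ and the cover does not split. Thus $g=-g$, so $g=0$. As $m$ is arbitrary, the proposition follows from \eqref{eq:approx}.
\end{proof}

Next we restrict the indices to one residue class. Fix $n_1$ prime to $N$, and put
\[
\cN=\{n>0:\ n\equiv n_1\pmod{2N}\}.
\]
For each integer $n\equiv n_1\pmod{2N}$ there is a unique $u_n\in\cU$ with $u_n^2=n/n_1$. For $n\in\cN$ define
\[
\alpha_n(f)=a_{\bm(u_n)^{-1}f}(n).
\]
Call an irreducible $\sigma\subset\cA_1$ \emph{relevant} if $a_f(n)\neq0$ for some $f\in\sigma\cap\cS^0$ and some $n\in\cN$. If $\sigma$ is not relevant, then every $\alpha_n$ vanishes on $\sigma\cap\cS^0$.

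\begin{lemma}\label{lem:rankone}
If $\sigma$ is relevant, then there are a linear form $\Lambda_\sigma$ and numbers $b_\sigma(n)$ such that
\[
\alpha_n(f)=b_\sigma(n)\Lambda_\sigma(f)\qquad\text{for all $n\in\cN$ and all $\cK$-fixed $f\in\sigma$.}
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:Wald}(2), the vectors of $\sigma$ fixed by $\SL_2(\Z_p)$ for all $p\notin S$ form a copy of $\otimes_{p\in S}\sigma_p$. The identity $\bm(u)^{-1}\bn(b)=\bn(u^{-2}b)\bm(u)^{-1}$ shows that every $\alpha_n$ is an $n_1$-functional on this space. Now apply Theorem~\ref{thm:Wald}(1).
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:eigen}}

We keep the class $\cN$ fixed, and show that the sequences $b_\sigma$ are interpolated by elements of $\T$. In what follows, $c$ is a \emph{negative} integer with $c\equiv n_1\pmod{2N}$.

\begin{lemma}\label{lem:Z}
Let $\sigma$ be relevant, and let $\pi=\pi_\sigma\otimes\chi_c$.
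\begin{enumerate}
\item If $F\in\pi$, $Q_c(x)=n>0$, and $z$ is either fixed point of $x$, then the $n$-th coefficient of $Z(\varphi,F)$ is $2J_{x,z}(\varphi,F)$.
\item The map $Z\colon\omega_c\otimes\pi\to\C[[q^{\Q}]]$ has values in $\sigma=\sigma_\ell\otimes\sigma^\ell$. It is the tensor product of equivariant maps $\omega_{c,\ell}\otimes\pi_\ell\to\sigma_\ell$ and $\omega_c^\ell\otimes\pi^\ell\to\sigma^\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p\in S$, the number $c$ lies in the same class in $\Q_p^\times/\Q_p^{\times2}$ as the elements of $\cN$. So $\sigma_p$ has a nonzero $c$-functional. For $p\notin S$ this holds by Theorem~\ref{thm:Wald}(2). Let $\Pi=\otimes\Pi_p$ be the space of $G(\A_f)$-coinvariants of $\omega_c\otimes\pi$. By Theorem~\ref{thm:Wald}(3), each $\Pi_p$ is indecomposable, and the maximal semisimple quotient of $\Pi$ is $\sigma$.

The involution $\varphi\mapsto\check\varphi$ commutes with both group actions. So it acts by a sign on each $\Pi_p$, and hence on $\Pi$. Since $\Pi$ maps onto the space $\sigma$ of forms of weight $\frac32$, this sign is $+1$ by \eqref{eq:even}. The form $J_{x,z}$ factors through $\Pi$, so (1) follows from \eqref{eq:conj}.

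By Theorem~\ref{thm:GKZ}, $Z$ is a $\Gt$-map from $\Pi$ to the space of cusp forms, which is semisimple. So it factors through the quotient $\otimes\sigma_p$ of $\otimes\Pi_p$. Part (2) now follows from multiplicity one.
\end{proof}

\begin{proposition}\label{prop:families}
There is a collection $\mathcal P$ of sequences $P=(P_n)_{n\in\cN}$ of elements of $\T$ such that, for every relevant $\sigma$,
\begin{enumerate}
\item for every $P\in\mathcal P$, the sequence $(P_n(F_\sigma))_n$ is a scalar multiple of $(b_\sigma(n))_n$, and
\item for some $P\in\mathcal P$, this sequence is nonzero.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.} We attach a sequence to each pair $(c,\varphi^\ell)$, where $\varphi^\ell\in C_c^\infty(V(\A_f^\ell))$ has values in $R$ and is fixed by $\cK$ under $\omega_c$.

Let $n\in\cN$, and choose $x\in V(\Q)$ with $Q_c(x)=n$. Then $x^2=n/c=w^2$ for a unique $w\in1+N\Z_\ell$. In particular $\ell$ splits in $\Q(\sqrt{nc})$. Put $x_0=\diag(1,-1)$, and choose $g_n\in G(\Q_\ell)$ with $g_n^{-1}xg_n=wx_0$.

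Let $z$ be a fixed point of $x$. The elliptic curves attached to $z$ have complex multiplication by $\Q(x)$ and good ordinary reduction. One eigenline of $x$ in the rational Tate module $\Q_\ell^2$ belongs to the formal group, and replacing $z$ by $\bar z$ exchanges the two eigenlines. Let $z_n$ be the fixed point for which this is the $w$-eigenline. For $F\in\cX$, with $F_c$ as in \eqref{eq:Fc}, define
\begin{equation}\label{eq:P}
P_n(F)=\int_{G_x(\Q)\backslash\left(G_x(\Q_\ell)\times G(\A_f^\ell)\right)}\varphi^\ell(g^{-1}xg)\,L_{F_c}([z_n,tg_ng])\,dt\,dg .
\end{equation}
Here $dt$ gives volume $1$ to the maximal compact subgroup $W_\ell$ of $G_x(\Q_\ell)$. We fix an open subgroup $W^\ell$ of the $\Gamma_0(M_c)$-level subgroup of $G(\A_f^\ell)$ which fixes $\varphi^\ell$, and give it volume $12$.

The integrand is invariant under $W_\ell\times W^\ell$. So \eqref{eq:P} is a finite weighted sum of values of $L_{F_c}$, with weights independent of $F$. The weights lie in $R$, because a finite subgroup of $G_x(\Q)$ has order dividing $12$.

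At a point $[z_n,tg_ng]$ of $X_0(M_c\ell^e)$, the $\ell$-adic Tate module is the direct sum of its intersections with the two eigenlines of $x$. The level subgroup of order $\ell^e$ comes from the $w$-eigenline, so it is the canonical subgroup. Thus the point lies in $X_0(M_c)^{\mathrm{ord}}$, and as a point of $X_0(M_c)$ it does not depend on $e$. Its endomorphism ring is maximal at $\ell$, so it is a canonical lift and is defined over $R$. By Lemma~\ref{lem:Tvalued}, we have $P_n\in\T$.

\emph{Proof of (1).} Let $\sigma$ be relevant, and put $F=(F_\sigma)_c$. Choose a principal congruence subgroup $W'\subset G(\Z_\ell)$ which fixes $F$. Let $\varphi_\ell$ be the indicator function of the compact open set
\[
\{w'k^{-1}x_0k:\ w'\in1+N\Z_\ell,\ k\in W'\}\subset V(\Q_\ell).
\]
For $x$ as above, $\varphi_\ell(g^{-1}xg)\neq0$ exactly when $g\in G_x(\Q_\ell)g_nW'$. Therefore
\[
J_{x,z_n}(\varphi_\ell\otimes\varphi^\ell,F)=\kappa\,P_n(F_\sigma),
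\]
where $\kappa\neq0$ depends only on $W'$ and the measures, and not on $n$.

Let $f=Z(\varphi_\ell\otimes\varphi^\ell,F)$. By Lemma~\ref{lem:Z}(2), $f\in\sigma$. It is fixed by $\cK$, and by \eqref{eq:Weil} it is fixed by $\bm(u)$ for all $u\in\cU$. Lemmas~\ref{lem:Z}(1) and~\ref{lem:rankone} give
\begin{equation}\label{eq:prop}
2\kappa\,P_n(F_\sigma)=a_f(n)=\alpha_n(f)=b_\sigma(n)\Lambda_\sigma(f).
\end{equation}
This proves (1). The definition \eqref{eq:P} and the first equality in \eqref{eq:prop} are valid for an arbitrary $\varphi^\ell$.

\emph{Proof of (2).} Choose $n_0\in\cN$ such that the $n_0$-th coefficient does not vanish on $\sigma\cap\cS^0$. Let $F'$ be the newform attached to $F_\sigma\otimes\chi_{n_0}$, and let $\pi'$ be its representation. By Theorem~\ref{thm:Wald}(4), $L(F',1)\neq0$. Let $K$ be the field given by Theorem~\ref{thm:GZ} for $F'$, and let $D$ be its discriminant.

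The primes in $S$ split in $K$, so there is an integer $j$ with $Dj^2\equiv1\pmod{2N}$. Take $c=n_0Dj^2$. Let $x$ and $z=z_{n_0}$ be the data chosen above for $n_0$. Then $G_x(\Q)=K^\times/\Q^\times$, and $\pi:=\pi_\sigma\otimes\chi_c$ equals $\pi'\otimes\chi_D$. Consider the linear form
\[
I(\Phi)=\int_{G_x(\Q)\backslash G_x(\A_f)}L_\Phi([z,t])\,dt
\]
on cusp forms $\Phi$ of weight $2$.

The Heegner points which define $y_K$ form the $G_x(\A_f)$-orbit of some point $[z,g]$. So $I(gF')$ is a nonzero multiple of the logarithm of $y_K$ with respect to $F'$. By Lemma~\ref{lem:log}, $I$ is nonzero on $\pi'$. The locally constant function $[\tau,g]\mapsto\operatorname{sgn}(\operatorname{Im}\tau)\chi_D(\det g)$ is constant on the points $[z,t]$, and multiplication by it carries $\pi'$ onto $\pi$. Hence $I$ is nonzero on $\pi$.

Write $F=(F_\sigma)_c=F_\ell\otimes F^\ell$. The representation $\pi_\ell$ is tempered. Up to scalars, it has a unique linear form invariant under the diagonal torus \cite{W80}, namely integration over $\Q_\ell^\times$ in the Kirillov model. This form does not vanish on $F_\ell$. Since $g_{n_0}$ conjugates $G_x(\Q_\ell)$ to the diagonal torus and $F^\ell$ generates $\pi^\ell$, there is $g\in G(\A_f^\ell)$ with $I(g_{n_0}gF)\neq0$.

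Up to a nonzero constant, \eqref{eq:P} can be written as
\[
P_{n_0}(F_\sigma)=\int_{G_x(\A_f^\ell)\backslash G(\A_f^\ell)}\varphi^\ell(g^{-1}xg)\,I(g_{n_0}gF)\,dg .
\]
The map $g\mapsto g^{-1}xg$ identifies the domain with a closed subset of $V(\A_f^\ell)$. So the integral is nonzero for some $\varphi^\ell$ of small support.

We must still arrange that $\varphi^\ell$ is $\cK$-fixed. Take $\varphi_\ell$ as in the proof of (1). By Lemma~\ref{lem:Z}(2),
\[
Z(\varphi_\ell\otimes\varphi^\ell,F)=f_\ell\otimes\zeta(\varphi^\ell)
\]
for a fixed $f_\ell\in\sigma_\ell$ and a $\Gt^\ell$-map $\zeta$ to $\sigma^\ell$. By Theorem~\ref{thm:Wald}(1), the $n_0$-th coefficient on $\sigma$ is a tensor product $\Lambda_\ell\otimes\Lambda^\ell$ of linear forms. The first equality in \eqref{eq:prop} becomes
\[
2\kappa\,P_{n_0}(F_\sigma)=\Lambda_\ell(f_\ell)\,\Lambda^\ell(\zeta(\varphi^\ell)).
\]
We have shown that this is nonzero for some $\varphi^\ell$. So $\Lambda_\ell(f_\ell)\neq0$ and $\zeta$ is surjective. As $\cK$ is compact, $\zeta$ is also surjective on $\cK$-fixed vectors. By the choice of $n_0$, the form $\Lambda^\ell$ does not vanish on the $\cK$-fixed vectors of $\sigma^\ell$. Thus $P_{n_0}(F_\sigma)\neq0$ for some $\cK$-fixed $\varphi^\ell$.

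Finally, $\omega_c^\ell$ is defined over the field generated by $\mu_8$ and the roots of unity of order prime to $\ell$. Its $\cK$-fixed vectors are therefore spanned by $R$-valued ones. This proves (2).
\end{proof}

We can now prove that the Fourier coefficients generate a finitely generated Hecke module.

\begin{theorem}\label{thm:fg}
There is a finite set $\Sigma_0$ of positive integers prime to $N$ with the following property. For every positive integer $n$ prime to $N$, there are operators $h_s\in\widehat\cH$ such that
\[
a_f(n)=\sum_{s\in\Sigma_0}a_{h_sf}(s)\qquad\text{for all }f\in\widehat\cS .
\]
\end{theorem}

\begin{proof}
There are finitely many classes modulo $2N$, so it is enough to treat $n\in\cN$. We use twice that $\T$ is Noetherian.

First, the ideal generated by all terms of all sequences in $\mathcal P$ is generated by the terms of finitely many sequences $P^{(1)},\dots,P^{(k)}$. Put $\mathbf P_n=(P_n^{(1)},\dots,P_n^{(k)})\in\T^k$. Let $\sigma$ be relevant. By Proposition~\ref{prop:families}(2), the ideal does not vanish at $F_\sigma$. Together with Proposition~\ref{prop:families}(1), this gives a \emph{nonzero} vector $\boldsymbol\mu_\sigma\in\C_\ell^k$ such that
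\[
\mathbf P_n(F_\sigma)=b_\sigma(n)\boldsymbol\mu_\sigma\qquad\text{for all }n\in\cN .
\]

Second, the submodule of $\T^k$ generated by all $\mathbf P_n$ is generated by the $\mathbf P_s$ with $s$ in a finite set $\Sigma_0\subset\cN$. Given $n$, write $\mathbf P_n=\sum_st_s\mathbf P_s$ with $t_s\in\T$. Evaluating at $F_\sigma$ gives
\begin{equation}\label{eq:relation}
b_\sigma(n)=\sum_{s\in\Sigma_0}t_s(F_\sigma)\,b_\sigma(s)\qquad\text{for every relevant }\sigma .
\end{equation}

The space $\cS^0$ is the direct sum of the spaces $\sigma\cap\cS^0$. Let $t\in\T$ act on $\sigma\cap\cS^0$ by the scalar $t(F_\sigma)$. By \eqref{eq:relation} and Lemma~\ref{lem:rankone}, we have $\alpha_n(f)=\sum_s\alpha_s(t_sf)$ for all $f\in\cS^0$; both sides vanish on the summands which are not relevant. Replacing $f$ by $\bm(u_n)f$, we obtain the required identity on $\cS^0$, with
\[
h_s=\bm(u_s)^{-1}\,t_s\,\bm(u_n).
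\]

We claim that on the forms in $\cS^0$ of any fixed level $N\ell^e$, the operator $h_s$ agrees with an element of $\cH$. Each $\bm(u)$ is a diamond operator there, and $t_s$ is a polynomial over $R$ in the $T_p$. By Theorem~\ref{thm:Wald}(2), $T_p$ acts as $T(p^2)(p^{-1}[p])^{-1}$, and $p^{-1}[p]$ has finite order at this level. This proves the claim.

By Lemma~\ref{lem:norm} and Proposition~\ref{prop:dense}, $h_s$ extends to an element of $\widehat\cH$, and the identity extends to $\widehat\cS$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Sigma$ be the set of square-free parts of the numbers $ds$ with $d\mid N$ and $s\in\Sigma_0$. Let $f\in S_{\lambda+\frac12}(N\ell^e,\chi)$, and put $B=\sup|a_f(tm^2)|$ over $t\in\Sigma$ and $m\geq1$.

Write a given index as $dn$, where $n$ is prime to $N$ and $d$ is a product of primes in $S$. Since $8\mid N$, the form $g=\sum_ma_f(dm)q^m$ lies in $S_{\lambda+\frac12}(N\ell^e,\chi\chi_d)$ \cite[Prop.~1.5]{Sh}. Its coefficients in the square classes of the elements of $\Sigma_0$ have absolute value at most $B$. On this space each operator $[d']$ is multiplication by a unit. By \eqref{eq:Hecke}, the same bound therefore holds for $hg$ for every $h\in\cH$, and so for every $h\in\widehat\cH$. Theorem~\ref{thm:fg} gives $|a_f(dn)|=|a_g(n)|\leq B$. The coefficients of $f$ lie in a number field and have bounded denominators, so the suprema are attained.
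\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eigen}]
By Lemma~\ref{lem:norm}, $\cH$ acts on the space $\overline\cS\subset\overline{\mathbb F}_\ell[[q]]$ of reductions of elements of $\cS$ of norm at most $1$. Let $f$ be as in the theorem, with $\bar f\neq0$. Since $f$ has a weight and a character, $\bar f$ is an eigenvector for all of $\cH$.

We first check that only finitely many systems of eigenvalues occur. By Proposition~\ref{prop:dense}, $\bar f$ is the reduction of a form in $\cS^0$ of some level $N\ell^e$. The algebra $\cH$ is diagonalizable on the forms in $\cS^0$ of this level, and its image is an $\cO$-subalgebra of a finite product of copies of $\cO$. That product is integral over the image, so the system of $\bar f$ is the reduction of the system of an eigenform in $\cS^0$. By Theorem~\ref{thm:Wald}(2), it is determined by the reductions of a character modulo $N\ell^e$ and of a system $(A_F(p))_{p\notin S}$ with $F\in\cX$. There are finitely many possibilities for each.

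Now fix a system of eigenvalues, and let $\bar g\in\overline\cS$ be an eigenvector for it which is supported on indices prime to $N$. For $h\in\widehat\cH$, the reduction of $hg$ is a multiple of $\bar g$. By Theorem~\ref{thm:fg}, if the coefficients of $\bar g$ at the indices in $\Sigma_0$ vanish, then $\bar g=0$. So these eigenvectors form a space of dimension at most $\#\Sigma_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eta}]
The form $f(24z)$ has level $576$ and is supported on indices prime to $6$. The series $(\Theta^{\ell-1}f)(24z)$ is congruent to the form of level $576\ell^2$ obtained from $f(24z)$ by deleting the indices divisible by $\ell$. This is again an eigenform modulo $v$. By Theorem~\ref{thm:eigen}, the reductions of all the series $\Theta^{\ell-1}(f)$ lie in one finite-dimensional space $E$.

By \cite[Lemma 3.1]{Di}, $\Theta^{\ell-1}(f)$ is congruent to a form in $S_{\lambda+\ell^2-1+\frac12}(1,\nu_\eta^r)$. Fix $r$ modulo $24$ and a class of $\lambda$ modulo $\ell-1$. As $\lambda$ runs through this class, the reductions of the spaces $S_{\lambda+\frac12}(1,\nu_\eta^r)$ form an increasing chain, because $E_{\ell-1}\equiv1\pmod\ell$. Their intersections with $E$ stabilize. There are finitely many choices of the two classes, so $\lambda_0$ exists.
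\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:L}]
Let $\sum a(n)q^n$ be the form in the plus space of weight $k+\frac12$ and level $4$ which corresponds to $F$, normalized to have real algebraic coefficients. By \cite{KZ}, $\mathcal L(F,D)$ is a nonzero constant times $a(|D|)^2$. Every nonzero coefficient has the form $a(|D|m^2)$, and is the product of $a(|D|)$ and an algebraic integer. By Theorem~\ref{thm:main} with $N=4$, the largest value of $|a(|D|)|_v$ is attained at some $D_0$ with $|D_0|\leq4\max\Sigma$.
\end{proof}

\end{document}
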